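\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[The bumpy metric theorem in sub-Riemannian geometry]{The bumpy metric theorem for sub-Riemannian structures on arbitrary bracket generating distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bumpy metric theorem says that all closed geodesics of a generic Riemannian metric are nondegenerate. Its sub-Riemannian version was known for strictly normal geodesics on distributions of corank one. We prove it for all closed normal geodesics on any bracket generating distribution of constant rank, together with the theorems of Klingenberg--Takens and Kupka--Smale. The results hold inside each conformal class, and also for sub-Finsler metrics, reversible or not. We first show that for a generic metric no arc of a normal geodesic is abnormal. We then use the normal moving frames of Zelenko and Li to identify the obstruction to perturbing a Poincar\'e map with the infinitesimal automorphisms of the curvatures of the Jacobi curve. A small conformal change removes this obstruction, whatever the Young diagram of the curve.
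\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a smooth $n$-dimensional manifold and $\D\subset TM$ a bracket generating distribution of constant rank $m\geq2$. A \emph{sub-Finsler metric} on $\D$ is a positively $1$-homogeneous function $g:\D\to\R$, positive and smooth off the zero section, such that $g^2$ has positive definite Hessian along the fibers there. It is \emph{reversible} if $g(-v)=g(v)$, and \emph{sub-Riemannian} if $g^2$ is quadratic on the fibers. The function
\[
h(\lambda)=\max\{\langle\lambda,v\rangle:\ v\in\D_q,\ g(v)=1\},\qquad\lambda\in T_q^*M,
\]
is smooth outside the annihilator $\D^\perp$ of $\D$. Its Hamiltonian flow on $\mathcal H_g=\{h=1\}$ is the \emph{geodesic flow} $\varphi_g^t$; we do not assume it to be complete. The orbits are the \emph{normal extremals}. Their images under the projection $\pi:T^*M\to M$ are the \emph{normal geodesics}, parameterized by arc length.

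A closed orbit has a Poincar\'e map, which is a germ of a symplectic transformation of $(\R^{2n-2},0)$ defined up to conjugation. We call $g$ \emph{bumpy} if every closed normal geodesic is the projection of a closed orbit, and no root of unity is an eigenvalue of the linearized Poincar\'e map of a closed orbit.

Generic Riemannian metrics are bumpy by the theorem of Abraham and Anosov \cite{Ab,An}. Klingenberg and Takens \cite{KT} treated the higher jets of Poincar\'e maps, and Contreras and Paternain \cite{CP} the transversality of invariant manifolds. For fiberwise strictly convex Hamiltonians perturbed by potentials, see \cite{Ol,RR,CM,AB}. The closest result to ours is due to Aslani and Zhang \cite{AZ}. They proved that for a generic sub-Riemannian or reversible sub-Finsler metric on a fixed distribution \emph{of corank one}, all \emph{strictly normal} closed orbits are nondegenerate. To our knowledge, the problem has remained open without either of these two restrictions.

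There are two difficulties in the general case. First, a normal geodesic may contain abnormal arcs. Then it can branch \cite{MR}, and the usual perturbation argument breaks down (Remark \ref{rem:abn}). Chitour, Jean and Tr\'elat \cite{CJT} excluded such arcs for generic pairs $(\D,g)$, but here $\D$ is given and may be very degenerate. Second, the Hamiltonian is degenerate along the fibers, so the linearized flow is not described by the classical Jacobi equation.

In this paper we remove both restrictions, as well as reversibility, and we obtain the statements on jets and on invariant manifolds (Theorems \ref{th:ample}--\ref{th:KS}). The main tool is the theory of monotonic curves in Lagrange Grassmannians developed by Zelenko and Li \cite{ZL}. The first order obstruction to moving the linearized Poincar\'e map is the space of quadrics containing the Jacobi curve. The uniqueness of normal moving frames identifies this space with the infinitesimal automorphisms of the curvatures of the curve (Proposition \ref{pr:quad}). On the other hand, a conformal change can add any symmetric matrices to the diagonal blocks of the curvature without spoiling the normalization. Making these blocks have simple spectrum destroys the automorphisms.

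Simple spectrum of the curvature plays the same role in the nondegenerate case \cite{Co,RR}. The extension of jets of controls in subsection \ref{ss:ext} is a version of the results of Sontag \cite{So} and Coron \cite{Cor} on nonsingular controls, and we use the nilpotent approximation there as in \cite{ABR}. The covering argument in Section \ref{s:closed} follows the scheme of White \cite{Wh}.

\section{The main results}

\subsection{Ample curves and Jacobi curves}
Fix local coordinates on $M$ and a local frame $X_1,\dots,X_m$ of $\D$, and write $X_u=\sum u_iX_i$. Let $\gamma$ be a smooth horizontal curve, $\dot\gamma=X_{u(t)}(\gamma)$. For a vector field $Y$ along $\gamma$ set
\[
\nabla Y=\dot Y-A(t)Y,\qquad A(t)=\partial_qX_{u(t)}(\gamma(t)),\qquad Y_{ij}=\nabla^j\bigl(X_i\circ\gamma\bigr).
\]
For any covector $p(t)$ along $\gamma$ we have
\begin{equation}\label{leib}
\tfrac d{dt}\langle p,Y\rangle=\langle\dot p+pA,Y\rangle+\langle p,\nabla Y\rangle .
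\end{equation}

\begin{defin}[\cite{ABR}]
The curve $\gamma$ is \emph{ample at $t$} if the vectors $Y_{ij}(t)$, $1\le i\le m$, $j\geq0$, span $T_{\gamma(t)}M$. It is \emph{ample} if this holds for every $t$. A metric is \emph{ample} if all its normal geodesics are ample.
\end{defin}

The operator $\nabla$ does not depend on the coordinates. A change of frame adds to it an operator with values in $\D$. A regular reparameterization, of either orientation, multiplies it by a nonvanishing function. So ampleness depends only on $\D$ and on the unparameterized curve.

An arc of $\gamma$ is \emph{abnormal} if the system
\begin{equation}\label{abn}
\dot p+pA=0,\qquad\langle p,X_i\rangle=0\quad(1\le i\le m)
\end{equation}
has a nonzero solution on it. By \eqref{leib} a solution annihilates all $Y_{ij}$. Hence \emph{an ample curve has no abnormal arcs}. Put $L(q,u)=\frac12g(X_u(q))^2$. The normal extremals over a unit speed curve $\gamma$, also called its \emph{normal lifts}, are the solutions of
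\begin{equation}\label{nor}
\dot p+pA=L_q,\qquad\langle p,X_i\rangle=L_{u_i}\quad(1\le i\le m).
\end{equation}

We generate the geodesic flow by $H=\log h$, whose Hamiltonian field $\vec H$ agrees with that of $h$ on $\mathcal H_g$. The advantage is that replacing $g$ by $e^\psi g$, where $\psi\in C^\infty(M)$, replaces $H$ by $H-\psi$. Radial projection identifies every $\mathcal H_g$ with the $(2n-1)$-dimensional manifold $\mathcal S$ of rays in $T^*M\setminus\D^\perp$. Thus all geodesic flows act on $\mathcal S$.

Let $\lambda(t)$ be a normal extremal over $\gamma(t)$. The vertical subspace of $T_{\lambda(t)}\mathcal H_g$ is
\[
\Pi_{\lambda(t)}=\{\xi\in T^*_{\gamma(t)}M:\langle\xi,\dot\gamma(t)\rangle=0\}.
\]
The \emph{Jacobi curve} of the extremal is the curve of Lagrangian subspaces
\[
\Lambda(t)=(\varphi_g^{-t})_*\Pi_{\lambda(t)}\quad\text{in the symplectic space}\quad W=T_{\lambda(0)}\mathcal H_g/\R\vec H .
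\]

\subsection{Generic properties of the geodesic flow}
Throughout, $\G$ is any one of the following spaces of metrics on $\D$:
\begin{itemize}
\item all sub-Riemannian metrics;
\item all reversible sub-Finsler metrics;
\item all sub-Finsler metrics;
\item the conformal class $\{e^\psi g_0:\psi\in C^\infty(M)\}$ of a given sub-Finsler metric $g_0$.
\end{itemize}
We use the topology of $C^\infty$ convergence on compact sets. Then $\G$ is a $G_\delta$ subset of a separable Fr\'echet space, so it is a second countable Baire space. A property is \emph{generic} if it holds on a residual subset of $\G$.

\begin{theor}\label{th:ample}
A generic metric in $\G$ is ample. In particular, no arc of any of its normal geodesics is abnormal.
\end{theor}

Let $\mathcal J^k$ be the Lie group of $k$-jets at $0$ of symplectic germs of $(\R^{2n-2},0)$. The Poincar\'e map of a closed orbit is always taken for its least period.

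\begin{theor}\label{th:bumpy}
A generic metric in $\G$ is bumpy. Moreover, let $\mathcal Q_\nu\subset\mathcal J^{k_\nu}$, $\nu\in\mathbb N$, be open dense subsets invariant under conjugation. Then for a generic metric in $\G$ the $k_\nu$-jet of the Poincar\'e map of every closed orbit lies in $\mathcal Q_\nu$, for all $\nu$.
\end{theor}

\begin{theor}\label{th:KS}
For a generic metric in $\G$, the unstable manifold of any hyperbolic closed orbit is transversal in $\mathcal H_g$ to the stable manifold of any hyperbolic closed orbit.
\end{theor}

\subsection{Perturbations along an arc}\label{ss:arc}
Let $\lambda(t)$, $t_0\le t\le t_1$, be a normal extremal of $g$ whose projection $\gamma$ is embedded. In a neighborhood $O$ of this arc choose coordinates $(t,x)\in\R\times\R^{n-1}$ with $\gamma(t)=(t,0)$. Let $(p_t,p)$ be the dual coordinates, and let $p(t)$ be the value of $p$ at $\lambda(t)$.

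Denote by $\mathcal V\subset C^\infty(M)$ the space of functions with compact support in $O\cap\{t_0<t<t_1\}$ which vanish on $\gamma$ together with their differentials. For $\psi\in\mathcal V$ the curve $\lambda$ is still a normal extremal of $e^\psi g$. The functions $z=(x,p-p(t))$ are Darboux coordinates on each section $\{t=\mathrm{const}\}$ of $\mathcal H_{e^\psi g}$ near $\lambda(t)$. So the passage from the section $t=t_0$ to the section $t=t_1$ is a symplectic germ $P_\psi$ of $(\R^{2n-2},0)$.

\begin{theor}\label{th:pert}
Assume that $\gamma$ is ample. For every $k\geq1$ and every neighborhood $\mathcal N$ of $0$ in $\mathcal V$, the set $\{j^kP_\psi:\psi\in\mathcal N\}$ has nonempty interior in $\mathcal J^k$.
\end{theor}

\section{Proof of Theorem \ref{th:ample}}

\subsection{A transversality lemma}
Let $N$ be a manifold and $\Psi$ a map from an open subset of $\G\times N$ to $\R^c$. We call $\Psi$ \emph{admissible} if, for any $\psi_1,\dots,\psi_r\in C^\infty(M)$, the map
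\begin{equation}\label{fam}
(g,s,y)\mapsto\Psi\bigl(e^{s_1\psi_1+\dots+s_r\psi_r}g,\ y\bigr)
\end{equation}
and its partial derivatives of all orders in $(s,y)$ exist and are continuous in $(g,s,y)$. Maps built from the geodesic flow are admissible, by the dependence of solutions of differential equations on parameters. We say that $\Psi$ is \emph{submersive at $(g,y)$} if for some $\psi_1,\dots,\psi_r$ the differential of \eqref{fam} in $(s,y)$ is onto at $(g,0,y)$.

\begin{lemma}\label{l:trans}
Let $\Psi$ be admissible. A generic $g\in\G$ has the following property: if $\Psi(g,y)=0$ and $\Psi$ is submersive at $(g,y)$, then $d_y\Psi(g,y)$ is onto.
\end{lemma}

\begin{proof}
Each submersive point has a neighborhood $\mathcal W\times V$ on which the same functions $\psi_1,\dots,\psi_r$ work. Choose a compact neighborhood $C\subset V$ of its second component. By second countability, countably many of the sets $\mathcal W\times C$ cover all submersive points.

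Fix one of them. The set of $g\in\mathcal W$ for which $\Psi(g,\cdot)$ has a critical zero in $C$ is closed in $\mathcal W$. It has empty interior, by the finite-dimensional parametric transversality theorem applied to \eqref{fam} with $g$ fixed and $s$ small. So it is nowhere dense in $\G$.
\end{proof}

\subsection{Every jet of a horizontal curve has an ample extension}\label{ss:ext}
Fix a chart with a frame $X_1,\dots,X_m$. A horizontal curve with $u_1>0$ can be reparameterized so that $u=(1,w)$, where $w(t)\in\R^{m-1}$. Then the vectors $Y_{ij}(0)$ are polynomials in the \emph{jet variables} $w(0),w'(0),\dots$, with coefficients depending smoothly on $q=\gamma(0)$.

\begin{lemma}\label{l:ext}
For every point $q$ and every $k$-jet of $w$ at $0$, there is a polynomial $w$ with this $k$-jet whose trajectory from $q$ is ample at $0$.
\end{lemma}

\begin{proof}
Take privileged coordinates at $q$, with dilations $\delta_\varepsilon$. As $\varepsilon\to0$, the fields $X_i^\varepsilon=\varepsilon(\delta_\varepsilon^{-1})_*X_i$ converge in $C^\infty$ on compact sets to the nilpotent approximation $\widehat X_i$. The fields $\widehat X_i$ are polynomial and bracket generating, and their trajectories exist on $[0,1]$ for all controls in $L^2([0,1],\R^m)$ \cite{Be}. Consider the end-point map of this system from the origin. Its regular points form an open subset of $L^2$, and its critical points are the controls for which \eqref{abn} has a nonzero solution.

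There is a regular control with $u_1\equiv1$. Indeed, the fields $\widehat X_{(1,c)}$, $c\in\R^{m-1}$, form a bracket generating family. By the proof of Krener's theorem \cite[Chapter 8]{AS}, there are members $V_1,\dots,V_n$ of this family and small $\tau_i>0$ at which the map
\[
(\tau_1,\dots,\tau_n)\mapsto e^{\tau_nV_n}\circ\dots\circ e^{\tau_1V_1}(0)
\]
has rank $n$. Changing $\tau_i$ has the same effect as multiplying the control on the $i$th interval by a constant. So the corresponding piecewise constant control, extended to $[0,1]$ with $u_1\equiv1$, is regular.

Let $w_*$ be a polynomial with the given $k$-jet. Polynomials divisible by $t^{k+1}$ are dense in $L^2$. Hence there is such a polynomial $v$ for which the control $(1,w_*(0)+v)$ is regular. Its trajectory is ample at $0$. Otherwise, by \eqref{leib}, some nonzero solution of $\dot p+pA=0$ would make all $\langle p,\widehat X_i\rangle$ vanish to infinite order at $0$. These functions are analytic, so they would vanish on $[0,1]$, contradicting regularity.

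Now let $\gamma$ be the trajectory of the original system with $w(t)=w_*(t)+v(t/\varepsilon)$. This $w$ has the required $k$-jet. The curve $\tau\mapsto\delta_\varepsilon^{-1}\gamma(\varepsilon\tau)$ is the trajectory of the fields $X_i^\varepsilon$ with the control $(1,w_*(\varepsilon\tau)+v(\tau))$. These data converge in $C^\infty$ to the nilpotent ones. Ampleness at $0$ follows from the nonvanishing of one minor, which depends continuously on finite jets of the data. So it holds for small $\varepsilon$.
\end{proof}

Let $\mathcal M$ be the countable family consisting of the determinants of all $n$-tuples of vectors $Y_{ij}(0)$, and of all their partial derivatives in the jet variables.

\begin{lemma}\label{l:codim}
Suppose that a trajectory with control $(1,w)$ is not ample at $0$. Then for every $c$ there are $Q_1,\dots,Q_c\in\mathcal M$ which vanish at its jet, and whose differentials with respect to the jet variables of positive order are linearly independent there.
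\end{lemma}

\begin{proof}
Put $k_0=0$ and suppose that $k_{i-1}$ has been chosen. Freeze $q$ and the $k_{i-1}$-jet of $w$. By Lemma \ref{l:ext}, one of the determinants is a nonzero polynomial in the remaining jet variables. Choose $k_i>k_{i-1}$ so that this determinant involves only jet variables of order at most $k_i$.

This polynomial vanishes at the jet of our trajectory. Hence one of its partial derivatives $Q_i$, possibly of order zero, vanishes there and has a nonzero derivative there in a variable $y_i$ of order in $(k_{i-1},k_i]$. The matrix $(\partial Q_i/\partial y_j)$ is triangular with nonzero diagonal.
\end{proof}

\subsection{Jets of normal geodesics}
Let $\lambda\in\mathcal H_g$ be such that the geodesic issuing from $\lambda$ has $u_1>0$ in our chart. Reparameterize this geodesic so that its control is $(1,w(\tau))$.

\begin{lemma}\label{l:jets}
Consider the metrics $e^{s\psi}g$ with $\psi(\pi(\lambda))=0$, and keep $\lambda$ fixed. Then $w(0)$ does not change. For every $k$, the derivatives of $(w'(0),\dots,w^{(k)}(0))$ in $s$ at $s=0$ span $\R^{(m-1)k}$ as $\psi$ varies.
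\end{lemma}

\begin{proof}
Write $\pi_*\vec H=u_1X_{(1,w)}$. This defines $u_1$ and $w$ as functions on an open subset of $T^*M$, and they do not change when $H$ is replaced by $H-s\psi$. By the strong convexity of $g$, the differential $dw$ maps $\Pi_\lambda$ onto $\R^{m-1}$. The reparameterized extremals are the integral curves of $(\vec H+s\,d\psi)/u_1$, where $d\psi$ is regarded as a vertical vector field.

Choose coordinates $(\tau,x)$ in which the unperturbed geodesic is $(\tau,0)$. Take $\psi=\tau^{j-1}\langle\xi,x\rangle$ near the origin, with $j\geq1$. The covector $\xi\,dx$ is an arbitrary element of $\Pi_\lambda$. By the variational equation, the first variations of the extremal and of its control are
\[
\delta\lambda(\tau)=\frac{\tau^j}{j\,u_1(\lambda)}\,\xi\,dx+O(\tau^{j+1}),\qquad
\delta w(\tau)=\frac{\tau^j}{j\,u_1(\lambda)}\,dw(\xi\,dx)+O(\tau^{j+1}).
\]
So $w^{(j)}(0)$ can be varied arbitrarily, with no variation of the lower derivatives. Let $j=1,\dots,k$.
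\end{proof}

Now choose countably many charts with frames so that every nonzero vector of $\D$ has $u_1>0$ in one of them. For each of them, and for each tuple $Q_1,\dots,Q_{2n}\in\mathcal M$, let $\Psi(g,\lambda)\in\R^{2n}$ be the value of this tuple at the jet of the geodesic of $g$ issuing from $\lambda\in\mathcal S$. We get countably many admissible maps. Let $g$ satisfy the conclusion of Lemma \ref{l:trans} for all of them.

Suppose that a geodesic of $g$ is not ample at some point. By Lemmas \ref{l:codim} and \ref{l:jets}, one of the maps $\Psi$ vanishes and is submersive at the corresponding pair $(g,\lambda)$. Then $d_\lambda\Psi$ is onto, which is impossible because $\dim\mathcal S=2n-1$. Theorem \ref{th:ample} is proved. $\Box$

\section{Proof of Theorem \ref{th:pert}}

\subsection{The Jacobi curve of an ample geodesic}

\begin{lemma}\label{l:full}
If a normal geodesic is ample, then for every open interval $I$ in its domain the subspaces $\Lambda(t)$, $t\in I$, span $W$.
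\end{lemma}

\begin{proof}
A vector which is skew-orthogonal to these Lagrangian subspaces belongs to all of them. Represent it by $\xi\in T_{\lambda(0)}\mathcal H_g$ and put $\xi(t)=(\varphi_g^t)_*\xi$. Then $\pi_*\xi(t)=\beta(t)\dot\gamma(t)$ on $I$. The flow preserves the Liouville form on $\mathcal H_g$, and the value of this form on $\xi(t)$ is $\beta(t)$. So $\beta$ is constant on $I$.

After subtracting $\beta\vec H$ we may assume that $\xi(t)=(0,\delta p(t))$ is vertical on $I$. The variation of the curve is then zero, and hence so is the variation of its control. Linearizing \eqref{nor}, we see that $\delta p$ solves \eqref{abn}. Thus $\delta p=0$.
\end{proof}

We use the notation of subsection \ref{ss:arc}. Since $\partial H/\partial p_t=1$ along $\lambda$, the hypersurface $H=\psi$ is given near $\lambda$ by an equation $p_t+K_\psi(t,x,p)=0$. Its orbits, parameterized by the coordinate $t$, are the solutions of the system with the Hamiltonian $K_\psi$. If $\psi=O(|x|^j)$ with $j\geq2$, the implicit function theorem gives
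\begin{equation}\label{K}
K_\psi=K_0-\psi+O(|z|^{j+1}).
\end{equation}

Identify $W$ with $\R^{2n-2}$ by the coordinates $z$ on the section $t=t_0$. Let $\Phi^\psi_t$ be the linearized flow of $K_\psi$ from $t_0$ to $t$, and write $\Phi_t=\Phi_t^0$. The Jacobi curve of $\lambda$ for the metric $e^\psi g$ is
\[
\Lambda_\psi(t)=(\Phi_t^\psi)^{-1}\{x=0\},\qquad\Lambda=\Lambda_0 .
\]
Up to a fixed sign, its velocity is the quadratic form $\partial_p^2K_\psi$. This form is semidefinite because $h$ is convex on the fibers. Replacing the symplectic form $\omega$ of $W$ by $-\omega$ if necessary, we may assume that the curves $\Lambda_\psi$ are monotonically nondecreasing. Ampleness of $\gamma$ does not involve the metric, so Lemma \ref{l:full} applies to all of them.

\begin{lemma}\label{l:sub}
Suppose that no nonzero homogeneous polynomial of degree $k+1$ on $W$ vanishes on all $\Lambda(t)$, $t_0<t<t_1$. Then the map $\psi\mapsto j^kP_\psi$, restricted to a suitable finite-dimensional subspace of $\mathcal V$, is a submersion at $0$.
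\end{lemma}

\begin{proof}
The Lie algebra of $\mathcal J^k$ consists of the Hamiltonians with terms of degrees $2,\dots,k+1$. The derivative of $P_0^{-1}\circ P_{s\psi}$ at $s=0$ is a Hamiltonian field. Its Hamiltonian is the integral over $[t_0,t_1]$ of $\partial_sK_{s\psi}|_{s=0}$ composed with the unperturbed flow.

Take $\psi=\beta(t)f(x)$ near $x=0$, where $f$ is homogeneous of degree $j$ and $2\le j\le k+1$. By \eqref{K} this Hamiltonian equals
\[
-\int_{t_0}^{t_1}\beta(t)\,f\bigl(x(\Phi_tz)\bigr)\,dt+O(|z|^{j+1}).
\]
The functions $x_i\circ\Phi_t$ span the annihilator of $\Lambda(t)$, which $\omega$ identifies with $\Lambda(t)$. So, as $\beta$ and $f$ vary, the leading terms span $\sum_tS^j\Lambda(t)\subset S^jW$.

The annihilator of this sum consists of the homogeneous polynomials of degree $j$ vanishing on all $\Lambda(t)$. It is zero, since such a polynomial could be multiplied by one of degree $k+1-j$. Thus every leading term of every degree $j$ is attained, and the differential is onto.
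\end{proof}

\subsection{Normal moving frames and quadrics containing the curve}
We recall the result of \cite{ZL} in the form we need. Let $\Lambda(t)$, $t\in I$, be a monotonically nondecreasing curve of Lagrangian subspaces of $W$. Let $\Lambda^{(i)}(t)$ be the span of the derivatives of order at most $i$ of its sections. Assume that
\begin{equation}\label{equi}
\text{each }\dim\Lambda^{(i)}(t)\text{ is constant on }I,\qquad\Lambda^{(i)}(t)=W\text{ for large }i.
\end{equation}
The Young diagram of the curve has $\dim\Lambda^{(i)}-\dim\Lambda^{(i-1)}$ boxes in its $i$th column. Merging rows of equal length gives the reduced diagram $\Delta$, with rows $\Upsilon_1,\dots,\Upsilon_d$. Let $r_i$ be the number of rows merged into $\Upsilon_i$. Write $l$ and $r$ for the left and right shifts in $\Delta$.

A \emph{normal moving frame} is a Darboux frame made of $r_i$-tuples $E_a(t),F_a(t)$, $a\in\Upsilon_i$, such that the $E_a(t)$ span $\Lambda(t)$ and
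\begin{equation}\label{str}
E_a'=\begin{cases}F_a,&a\text{ is first in its row},\\ E_{l(a)},&\text{otherwise},\end{cases}
\qquad
F_a'=\sum_{b\in\Delta}E_bR_t(a,b)-F_{r(a)}.
\end{equation}
The term $F_{r(a)}$ is omitted if $a$ is last in its row. The curvature matrices satisfy $R_t(b,a)=R_t(a,b)^T$, together with the normalization conditions of \cite[Definitions 1 and 2]{ZL}. \emph{These conditions concern only the blocks with $a\neq b$.}

By \cite[Theorem 1]{ZL}, a normal moving frame exists. The other normal moving frames are exactly $(E_aU_i,F_aU_i)$, $a\in\Upsilon_i$, with constant matrices $U_i\in O(r_i)$. Their curvature matrices are $U_j^{-1}R_t(a,b)U_i$ for $a\in\Upsilon_i$ and $b\in\Upsilon_j$.

\begin{prop}\label{pr:quad}
Under assumption \eqref{equi}, the space of quadratic forms on $W$ vanishing on all $\Lambda(t)$, $t\in I$, is isomorphic to the space of tuples $(\Omega_1,\dots,\Omega_d)$, $\Omega_i\in\mathfrak{so}(r_i)$, such that
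\begin{equation}\label{comm}
\Omega_jR_t(a,b)=R_t(a,b)\Omega_i\qquad\text{for all }t\in I,\ a\in\Upsilon_i,\ b\in\Upsilon_j .
\end{equation}
In particular, it is zero if in each row there is a box $a$ for which $R_t(a,a)$ has simple spectrum at some $t$.
\end{prop}

\begin{proof}
Write a quadratic form as $\omega(Zz,z)$ with $Z\in\mathfrak{sp}(W)$. It vanishes on the Lagrangian subspace $\Lambda(t)$ if and only if $Z\Lambda(t)\subset\Lambda(t)$.

Suppose this holds for all $t\in I$. Then $e^{sZ}$ takes a normal moving frame of $\Lambda$ to a normal moving frame of the same curve, with the same matrices $R_t$. Hence
\[
e^{sZ}E_a=E_aU_i(s),\qquad e^{sZ}F_a=F_aU_i(s),\qquad U_j(s)^{-1}R_t(a,b)U_i(s)=R_t(a,b).
\]
The matrices $\Omega_i=U_i'(0)$ satisfy \eqref{comm}, and they determine $Z$.

Conversely, assume \eqref{comm}. The frame $(E_ae^{s\Omega_i},F_ae^{s\Omega_i})$ solves the same linear system \eqref{str} as $(E_a,F_a)$. So it is the image of $(E_a,F_a)$ under a symplectic map independent of $t$. This map preserves every $\Lambda(t)$, and its derivative at $s=0$ is the required $Z$.

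Finally, a skew-symmetric matrix commuting with a symmetric matrix with simple spectrum is zero.
\end{proof}

\subsection{Removing the quadrics}

\begin{lemma}\label{l:kill}
Let $I\subset(t_0,t_1)$ be an open interval. There are arbitrarily small $\psi\in\mathcal V$, supported in $\{t\in I\}$, such that no nonzero quadratic form vanishes on all $\Lambda_\psi(t)$, $t\in I$.
\end{lemma}

\begin{proof}
The dimensions of the spaces $\Lambda^{(i)}(t)$ are lower semicontinuous. Shrinking $I$, we make them constant one after another, until the flag stabilizes. Its last term is then a constant subspace containing all $\Lambda(t)$, $t\in I$, and it equals $W$ by Lemma \ref{l:full}. So \eqref{equi} holds. Fix a normal moving frame on $I$.

Take $\psi=\frac12\chi(x)\,x^TS(t)x$. Here $\chi$ is a fixed cutoff function equal to $1$ near $0$, and $S(t)$ is a symmetric matrix with compact support in $I$. By \eqref{K} we have $\Phi_t^\psi=\Phi_tG_t$, where
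\begin{equation}\label{G}
G_t'=B(t)G_t,\qquad G_{t_0}=\mathrm{Id},\qquad B(t)=\Phi_t^{-1}\begin{pmatrix}0&0\\S(t)&0\end{pmatrix}\Phi_t .
\end{equation}
As $S(t)$ runs over the symmetric matrices, $B(t)$ runs over all elements of $\mathfrak{sp}(W)$ vanishing on $\Lambda(t)$. Hence we may choose $S$ so that
\[
B(t)E_a(t)=0,\qquad B(t)F_a(t)=\varepsilon\beta(t)E_a(t)C_i\qquad(a\in\Upsilon_i).
\]
Here $C_i=\mathrm{diag}(1,\dots,r_i)$, and $\beta$ is a bump function in $I$ with $\beta(t_*)=1$ for some $t_*$.

We have $\Lambda_\psi(t)=G_t^{-1}\Lambda(t)$ and $(G_t^{-1})'=-G_t^{-1}B(t)$. Therefore the Darboux frame $(G_t^{-1}E_a,G_t^{-1}F_a)$ satisfies \eqref{str} with the matrices
\[
\widetilde R_t(a,a)=R_t(a,a)-\varepsilon\beta(t)C_i,\qquad\widetilde R_t(a,b)=R_t(a,b)\quad(a\neq b).
\]
By \eqref{str}, the space $\Lambda_\psi^{(j)}$ is spanned by $\Lambda_\psi$ and the tuples $G_t^{-1}F_a$ with $a$ in the first $j$ columns. So $\Lambda_\psi$ satisfies \eqref{equi} and has the same Young diagram as $\Lambda$. The off-diagonal blocks have not changed, so the new frame is a normal moving frame of $\Lambda_\psi$.

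The discriminant of the characteristic polynomial of $R_{t_*}(a,a)-\varepsilon C_i$ is a polynomial in $\varepsilon$. It is nonzero because $C_i$ has simple spectrum. Thus all $\widetilde R_{t_*}(a,a)$ have simple spectrum for small $\varepsilon\neq0$, and Proposition \ref{pr:quad} applies.
\end{proof}

Lemma \ref{l:kill}, followed by Lemma \ref{l:sub} for the perturbed metric, proves Theorem \ref{th:pert} for $k=1$. This holds for every subarc of $\gamma$.

\subsection{Higher jets}
Let $\ell$ be the dimension of the space of homogeneous polynomials of degree $k+1$ on $W$. Choose $t_0=\tau_0<\tau_1<\dots<\tau_\ell<t_1$. We perturb the metric successively over the intervals $(\tau_{i-1},\tau_i)$. The $i$th perturbation does not change the Jacobi curve for $t\le\tau_{i-1}$.

Suppose that, before the $i$th step, a nonzero homogeneous polynomial $f$ of degree $k+1$ vanishes on the Jacobi curve at $\tau_1,\dots,\tau_{i-1}$. By the case $k=1$, arbitrarily small perturbations over $(\tau_{i-1},\tau_i)$ make the linearized flow at time $\tau_i$ fill an open subset of $Sp(W)$. This group is transitive on $W\setminus\{0\}$. So the union of the resulting subspaces $\Lambda_\psi(\tau_i)$ has nonempty interior in $W$, and $f$ does not vanish on one of them. We make the corresponding perturbation. If there is no such $f$, we do nothing.

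At each step the space of polynomials vanishing at the chosen times loses a dimension, unless it is already zero. After $\ell$ steps we obtain an arbitrarily small $\psi\in\mathcal V$ such that the hypothesis of Lemma \ref{l:sub} holds for $e^\psi g$. That lemma completes the proof of Theorem \ref{th:pert}. $\Box$

\begin{remark}\label{rem:abn}
Theorem \ref{th:pert} fails for an abnormal arc. A nonzero solution of \eqref{abn} gives a nonzero vector lying in all $\Lambda(t)$. By \eqref{G}, its image under the differential of $P_\psi$ does not depend on $\psi\in\mathcal V$. This is why Theorem \ref{th:ample} is needed first.
\end{remark}

\section{Proof of Theorems \ref{th:bumpy} and \ref{th:KS}}\label{s:closed}

\subsection{Free arcs}
A conformal factor acts on all parts of an orbit lying over its support. So we need an arc of the geodesic which the rest of it does not meet.

\begin{lemma}\label{l:lift}
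Let $\gamma$ be an ample horizontal curve of unit speed.
\begin{enumerate}
\item The infinite jet of $\gamma$ at $t$ is the jet of the geodesic issuing from at most one covector $\lambda_t\in\mathcal H_g$. In particular, $\gamma$ has at most one normal lift.
\item If $\lambda_t$ exists for every $t$, then $t\mapsto\lambda_t$ is a normal extremal.
\end{enumerate}
\end{lemma}

\begin{proof}
Define functions along $\gamma$ by $b_{i0}=L_{u_i}$ and $b_{i,j+1}=\dot b_{ij}-\langle L_q,Y_{ij}\rangle$. The values $Y_{ij}(t)$ and $b_{ij}(t)$ depend only on the jet of $\gamma$ at $t$. By \eqref{leib} and \eqref{nor},
\[
\langle\lambda_t,Y_{ij}(t)\rangle=b_{ij}(t)\qquad\text{for all }i,j.
\]
The $Y_{ij}(t)$ span the tangent space, which proves (1).

In case (2), the same equations show that $p(t)=\lambda_t$ is smooth, since locally $n$ of the $Y_{ij}$ form a frame along $\gamma$. Differentiating them and using \eqref{leib}, we get $\langle\dot p+pA-L_q,Y_{ij}\rangle=0$ for all $i,j$. Thus \eqref{nor} holds.
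\end{proof}

In particular, a closed normal geodesic of an ample metric lifts to a closed orbit with the same least period.

\begin{lemma}\label{l:free}
Let $g$ be ample. Let $\lambda(t)$, $t\in\R$, be either a closed orbit, or a nonclosed orbit tending to closed orbits $c_\pm$ as $t\to\pm\infty$. Denote its closure by $\Gamma$ and its projection by $\gamma$. Then there is $t_*$ such that $\lambda(t_*)$ is the only point of $\Gamma$ over $\gamma(t_*)$.
\end{lemma}

\begin{proof}
Suppose not. The set $\Gamma$ is compact and consists of at most three orbits. Cover it by countably many compact orbit arcs $\alpha$ on which $\pi$ is an embedding. By our assumption, the locally closed sets
\[
\{t:\gamma(t)\in\pi(\alpha),\ \lambda(t)\notin\alpha\}
\]
cover $\R$. By Baire's theorem, every interval contains a subinterval lying in one of them. On a smaller subinterval, $\gamma$ is a regular reparameterization of a part of the geodesic $\pi(\alpha)$. If the orientations agreed, Lemma \ref{l:lift}(1) would give $\lambda(t)\in\alpha$. So they are opposite.

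Let $\bar\gamma(s)=\gamma(\rho(s))$ be the reversed curve, parameterized with unit speed. Since $\Gamma$ is compact, $\rho$ is a decreasing diffeomorphism of $\R$. We have shown that, for a dense set of $s$, the jet of $\bar\gamma$ at $s$ is the jet of a geodesic issuing from a point of $\Gamma$. By compactness of $\Gamma$ this holds for all $s$. The curve $\bar\gamma$ is ample, so by Lemma \ref{l:lift}(2) it is the projection of one of the orbits in $\Gamma$.

If this orbit is $\lambda$, then $\gamma(\rho(s))=\gamma(s+s_0)$ for some constant $s_0$. At the solution of $\rho(s)=s+s_0$ we get $\rho'\dot\gamma=\dot\gamma$, which is absurd. Otherwise $\lambda$ is not closed and the orbit is one of $c_\pm$. Then $\bar\gamma$ is periodic, and hence so is $\gamma$. By Lemma \ref{l:lift}(1) the orbit $\lambda$ is closed, a contradiction.
\end{proof}

For a small open interval $I'\ni t_*$, the set $\Gamma\setminus\lambda(I')$ is compact and its projection misses $\gamma(t_*)$. So there is a neighborhood $O$ of $\gamma(t_*)$, with coordinates $(t,x)$, such that $\Gamma\cap\pi^{-1}(O)$ is a single arc $\lambda(I)$, on which $\gamma(t)=(t,0)$. We call it a \emph{free arc}.

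Let $\psi$ have compact support in $O$ and vanish on $\gamma$. Then $d\psi(\gamma(t))\in\Pi_{\lambda(t)}$. For any times $T_0,T_1$ the variational equation gives
\begin{equation}\label{var}
\frac d{ds}\Big|_{s=0}\varphi^{T_1-T_0}_{e^{s\psi}g}\bigl(\lambda(T_0)\bigr)=\int_{T_0}^{T_1}(\varphi_g^{T_1-t})_*\,d\psi(\gamma(t))\,dt .
\end{equation}
On the free arc, $d\psi(\gamma(t))$ can be any compactly supported section of $\Pi_{\lambda(t)}$. So Lemma \ref{l:full} yields the following.

\begin{cor}\label{c:span}
If $\lambda|_{[T_0,T_1]}$ passes through the free arc exactly once, then the vectors \eqref{var} and $\vec H$ span $T_{\lambda(T_1)}\mathcal S$.
\end{cor}

\subsection{Closed orbits}
In each of countably many charts covering $\mathcal S$, consider the admissible map
\[
\Psi(g,\lambda,T)=\varphi_g^T(\lambda)-\lambda,\qquad T>0.
\]
Suppose that $g$ is ample and that $\lambda$ lies on a closed orbit of least period $T$. Choose a free arc not containing $\lambda$. The derivative of $\Psi$ in $T$ is $\vec H$, so $\Psi$ is submersive at $(g,\lambda,T)$ by Corollary \ref{c:span}. The differential of $\Psi$ in $(\lambda,T)$ is onto exactly when $1$ is not an eigenvalue of the linearized Poincar\'e map. Call such a closed orbit \emph{simple}. By Theorem \ref{th:ample} and Lemma \ref{l:trans}, all closed orbits of a generic metric are simple.

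Let $\lambda_0$ lie on a simple closed orbit of a metric $g_0$, with least period $T_0$. Apply the implicit function theorem to the Poincar\'e map. We get a neighborhood $\mathcal W\times V$ of $(g_0,\lambda_0,T_0)$ in $\G\times(\mathcal S\times\R)$ with the following property. For $g\in\mathcal W$, the pairs $(\lambda,T)\in V$ with $\varphi_g^T(\lambda)=\lambda$ exist and all belong to one closed orbit $c_g$, whose least period is $T$. The orbit $c_g$, and the jets of its Poincar\'e map in suitable Darboux coordinates, depend continuously on $g$. By second countability, countably many such families contain all simple closed orbits of all metrics in $\G$.

Fix one family and one index $\nu$. The set of $g\in\mathcal W$ for which the $k_\nu$-jet of the Poincar\'e map of $c_g$ lies in $\mathcal Q_\nu$ is open. Let us show that it is dense in $\mathcal W$.

By Theorem \ref{th:ample} it suffices to approximate an ample $g\in\mathcal W$. Take a compact part of a free arc of $c_g$ and the corresponding space $\mathcal V$. For small $\psi\in\mathcal V$ we have $c_{e^\psi g}=c_g$. The Poincar\'e map of this orbit is $P'\circ P_\psi$, where $P'$ is the passage along the rest of the orbit. The germ $P'$ does not depend on $\psi$, because the arc is free. By Theorem \ref{th:pert}, the jet of $P'\circ P_\psi$ lies in the dense set $\mathcal Q_\nu$ for some arbitrarily small $\psi$.

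So the exceptional metrics lie in a countable union of nowhere dense sets. This proves the second assertion of Theorem \ref{th:bumpy}. For the first, take
\[
\mathcal Q_\nu=\{P\in Sp(2n-2,\R):\det(P^\nu-\mathrm{Id})\neq0\},
\]
and recall that closed normal geodesics of ample metrics lift to closed orbits. $\Box$

\subsection{Invariant manifolds}
In the same way, all pairs of hyperbolic closed orbits of all metrics in $\G$ belong to countably many families $(c_g^-,c_g^+)$, $g\in\mathcal W$. We take the sets $\mathcal W$ so small that the stable manifold theorem with parameters \cite{Ir} applies. It gives admissible parameterizations $\iota_g^-$ and $\iota_g^+$, by $(n-1)$-dimensional balls, of the local unstable manifold of the Poincar\'e map of $c_g^-$ and the local stable manifold of the Poincar\'e map of $c_g^+$. In charts of $\mathcal S$ put
\[
\Psi(g,y_-,y_+,T)=\varphi_g^T\bigl(\iota_g^-(y_-)\bigr)-\iota_g^+(y_+).
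\]
Every orbit in $W^u(c_g^-)\cap W^s(c_g^+)$ gives a zero of $\Psi$. The two manifolds are transversal along this orbit exactly when the differential of $\Psi$ in $(y_-,y_+,T)$ is onto there. By Theorem \ref{th:ample} and Lemma \ref{l:trans}, it remains to prove that $\Psi$ is submersive at its zeros when $g$ is ample.

Let $\lambda(t)$ be the orbit with $\lambda(0)=\iota_g^-(y_-)$. If it is closed, then it equals both $c_g^-$ and $c_g^+$, and transversality follows from hyperbolicity. Otherwise choose a free arc on it, and take $\psi$ as in \eqref{var}.

The support of $\psi$ misses a neighborhood of $\pi(c_g^-\cup c_g^+)$. So, for large $T'$, the metrics $e^{s\psi}g$ all have the same branch of the unstable manifold near $\lambda(-T')$, and the same branch of the stable manifold near $\lambda(T+T')$. The branches near $\lambda(T)$ are the images of these under the perturbed flow. By \eqref{var}, modulo $T_{\lambda(T)}W^u+T_{\lambda(T)}W^s$ we therefore have
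\[
\frac d{ds}\Big|_{s=0}\Psi(e^{s\psi}g,y_-,y_+,T)\equiv\int_{-T'}^{T+T'}(\varphi_g^{T-t})_*\,d\psi(\gamma(t))\,dt .
\]
By Corollary \ref{c:span}, transported by the flow, these vectors and $\vec H$ span $T_{\lambda(T)}\mathcal S$. Hence $\Psi$ is submersive, and Theorem \ref{th:KS} is proved. $\Box$

\section{Consequences for sub-Riemannian geodesic flows}

Theorem \ref{th:ample} and Lemma \ref{l:lift} show that the branching found in \cite{MR} is exceptional on every distribution.

\begin{cor}
For a generic metric in $\G$, two maximal normal geodesics with the same infinite jet at one point coincide. In particular, normal geodesics do not branch.
\end{cor}

Next let $M$ be compact, and fix a metric $g$ and a number $E$. If $U\in C^\infty(M)$ and $\max U<E$, then the level set $\{\frac12h^2+U=E\}$ is $\mathcal H_{g_U}$, where $g_U=\sqrt{2(E-U)}\,g$. The two flows on it differ by a time change, and $U\mapsto g_U$ is a homeomorphism onto the conformal class of $g$. This gives genericity in the sense of Ma\~n\'e.

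\begin{cor}
For a generic potential $U$ with $\max U<E$, the flow of $\frac12h^2+U$ on the energy level $E$ has the properties stated in Theorems \ref{th:bumpy} and \ref{th:KS}.
\end{cor}

Finally, the $3$-jets which are either hyperbolic or of twist type on the center manifold form an open dense invariant subset of $\mathcal J^3$ \cite{KT}. By the Birkhoff--Lewis theorem, in the form proved by Moser \cite{Mo}, a fixed point of twist type is a limit of other periodic points. So Theorem \ref{th:bumpy} gives the following alternative.

\begin{cor}
For a generic metric in $\G$, either all closed normal geodesics are hyperbolic, or there are infinitely many geometrically distinct closed normal geodesics.
\end{cor}

All these statements concern the geodesic flow, and hence normal geodesics. Strictly abnormal geodesics are not projections of its orbits and have no Poincar\'e map in the above sense.

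\end{document}
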